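\documentclass[a4paper,11pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{ques}[teo]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[teo]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pgen}[1]{\langle #1 \rangle}
\newcommand{\lpH}{\underline{\ell^pH}}
\newcommand{\eqtag}{\addtocounter{teo}{1}\tag{\theteo}}

\begin{document}

\begin{center}
\Large Amenable groups with non-trivial reduced $\ell^p$-cohomology.
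\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{1cm}

\centerline{\textsc{Abstract}}

\begin{center}
\parbox{10cm}{\small
For every $d\geq 2$ we construct a finitely generated amenable group whose reduced $\ell^p$-cohomology in degree $d$ is non-trivial for all $p\in\,]1,\infty[$ other than $2$. This disproves Gromov's vanishing conjecture for finitely generated amenable groups. The ingredients are a tower of finite wreath products, a vector-valued electrical circuit and a rigid ray in a lamplighter group.}
\end{center}

\section{Introduction}\label{s-intro}

This paper is concerned with whether amenability forces the reduced $\ell^p$-cohomology of a group to vanish. This cohomology is a quasi-isometry invariant which records the $p$-summable cocycles that are not limits of coboundaries. For $p=2$, Cheeger \& Gromov \cite{ChG} proved that it is trivial in all degrees for every infinite amenable group, with no finiteness assumption. Gromov \cite[\S{}8.$A_1$, p.226]{Gro} suggested that the exponent should be irrelevant. The resulting conjecture states that an infinite finitely generated amenable group has trivial reduced $\ell^p$-cohomology in all degrees and for all $p\in\,]1,\infty[$; see Tessera \cite[\S{}1.2]{Tes} or, more recently, Osin, Toyosawa \& Yang \cite{OTY}.

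Most of the evidence concerns degree one, where the problem can be phrased in terms of harmonic functions with gradient in $\ell^p$. Vanishing in that degree was obtained by Tessera \cite{Tes} for groups with controlled F{\o}lner sequences. Gournay obtained it for Liouville groups \cite{Go} and for groups whose return probability is at least $K_1e^{-K_2n^\gamma}$ with $\gamma<1$ \cite{Go-rad}. In higher degrees there are vanishing theorems for groups with an infinite centre or with infinitely many finite conjugacy classes, see \cite{Gro} and Kappos \cite{Kappos}. Non-vanishing does occur for non-unimodular solvable Lie groups (see Bourdon \& R\'emy \cite{BR2}), but these are not quasi-isometric to finitely generated amenable groups.

It turns out that, from degree two on, the theorem of Cheeger \& Gromov extends to no other exponent.

\begin{teo}[see Theorem \ref{tmain}]\label{tintro}
For every $d\geq 2$ there is a finitely generated group $G$, which is an extension of a locally finite group by $\zz^d$, such that the reduced $\ell^p$-cohomology of $G$ in degree $d$ is infinite dimensional for every $p\in\,]1,\infty[\,\setminus\{2\}$.
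\end{teo}

In particular $G$ is elementary amenable. A single cocycle serves for all $p<2$ and another one for all $p>2$. The theorem says nothing about degree one.

Here is the idea. The group is $G=A\rtimes H$, where $H$ is a product of lamplighter groups and $A$ is a locally finite group generated by involutions $a_x$, $x\in H$. As with the transport patterns of \cite{Go-rad}, cocycles are tested against $\ell^q$-chains, $q$ being the conjugate of $p$. The cocycle and the cycle are the current and the potential of an infinite ladder-shaped circuit drawn in $H$. They take values in $\ell^pA$ and $\ell^qA$. Along the ladder the potential tends to $0$, yet its pairing with the current remains constant. This is made possible by an infinite product of idempotents which converges in $\ell^s$ for $s>2$.

Several ideas are borrowed. Encoding a sequence of finite groups in one element of an unrestricted wreath product goes back to B.~H.~Neumann \& H.~Neumann \cite{NN}, and is close to the diagonal products of Brieussel \& Zheng \cite{BZ}. The infinite product is a non-commutative relative of the singular measures with Fourier coefficients in $\ell^s$, which produce $\ell^s$ zero divisors in abelian group rings (see Puls \cite{Puls}). The sign flip in Lemma \ref{tswitch} is the one familiar from Grover's algorithm \cite{Grover}.

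The algebraic tools are gathered in \S{}\ref{stools}. A non-vanishing criterion is given in \S{}\ref{sscrit}. The tower of finite groups and the infinite product are in \S{}\ref{sstower}. They yield two sequences of vectors (\S{}\ref{ssseq}), which are wired into a circuit in \S{}\ref{sscirc}. The group is built in \S{}\ref{sgroup}. The circuit is laid along a ray which has only short overlaps with its translates (\S{}\ref{ssray} and \S{}\ref{sslabel}). The translates of the circuit are dealt with in \S{}\ref{sstransl}, and \S{}\ref{ssproof} concludes.

No finiteness property beyond finite generation is claimed for our groups, and the construction uses new relations at arbitrarily large scales. The following restricted form of the problem is therefore not settled here.

\begin{ques}
Is there a finitely presented group as in Theorem \ref{tintro}? Can an infinite amenable group which acts properly and cocompactly on a contractible complex have non-trivial reduced $\ell^p$-cohomology for some $p\in\,]1,\infty[$?
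\end{ques}

\section{Cycles, finite groups and circuits}\label{stools}

\subsection{Notations and Definitions}\label{ssdef}

The degree $d\geq 2$ is fixed, $p\in\,]1,\infty[$ and $q=p/(p-1)$. Functions are real valued and $\pgen{f\mid g}=\sum_x f(x)g(x)$.

Let $G$ be a group with a word metric. A $k$-simplex is an element of $G^{k+1}$. The boundary $\del$ and the coboundary $\delta$ are the usual alternating sums. Let $C^k_p(G)$ be the space of functions on $G^{k+1}$ which, for every $R$, are $p$-summable on the simplices of diameter $\leq R$. These $\ell^p$-seminorms define its topology. The {\bfseries reduced $\ell^p$-cohomology} is
\[
\lpH^k(G)=\big(C^k_p(G)\cap\ker\delta\big)\big/\,\overline{\delta C_p^{k-1}(G)}.
\]
This is Pansu's definition \cite{Pan}. It agrees with the reduced group cohomology $\overline{H}{}^k(G,\ell^pG)$, see \cite[\S{}3]{BR}.

Group rings act on $\ell^p$-spaces by convolution. Let $Y$ be a finite group and $\chi:Y\to\{\pm1\}$ a character. Their {\bfseries projector} is the self-adjoint idempotent $e=\frac{1}{|Y|}\sum_y\chi(y)y$. It has norm $\|e\|_s=|Y|^{1/s-1}$. If $Y$ is generated by involutions $\lambda_1,\dots,\lambda_k$ (repetitions are allowed), call $\beta_i=\chi(\lambda_i)\lambda_i$ the {\bfseries signed generators} of $e$. Then
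\[\eqtag\label{eqgen}
\beta_ie=e\qquad\text{and}\qquad 1-e=\sum_{i}(1-\beta_i)c_i\quad\text{with } c_i\in\rr Y,\ \|c_i\|_1\leq|Y|.
\]
For the second identity, write $\chi(y)y$ as a word of length $\leq |Y|$ in the $\beta_i$, expand $1-\chi(y)y$ as a telescopic sum and average over $y$.

Let $H$ be a finitely generated group. Its elements will be called {\bfseries sites}. A {\bfseries labelling} is a map $\phi$ from $H$ to some group with $\phi(x)^2=1$ for all $x$. Its support is $\{x\mid\phi(x)\neq1\}$ and its translates are $\phi^h(x)=\phi(hx)$. The {\bfseries Dirac labelling} $\epsilon_x:H\to\zz/2$ has support $\{x\}$. A family of labellings is viewed as one labelling with values in the product group. Say that $\phi$ {\bfseries dominates} $\phi'$ on $F\subset H$ if, for all $x_1,\dots,x_k\in F$,
\[
\phi(x_1)\cdots\phi(x_k)=1\quad\Longrightarrow\quad\phi'(x_1)\cdots\phi'(x_k)=1.
\]

Given a labelling $\phi$, put $a_x=(\phi(hx))_{h\in H}$. Let $A_F$ be the group generated by $\{a_x\mid x\in F\}$ and let $A=A_H$. The group $H$ acts on $A$ by permuting coordinates, with $ha_xh^{-1}=a_{hx}$. The {\bfseries group of the labelling} is $G=A\rtimes H$. It is generated by $a_1$ and $H$, so it is finitely generated.

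\subsection{A criterion for non-vanishing}\label{sscrit}

In the next statement, chains and cochains on $H$ are vector valued, and $\del$ and $\delta$ involve no action on the coefficients.

\begin{prop}\label{tcrit}
Let $G=A\rtimes H$ be the group of a labelling and assume $A$ is locally finite. Let $u$ be a $(d-1)$-cocycle on $H$ with values in $\ell^pA$. Let $w$ be a $d$-chain on $H$ with values in $\ell^qA$, carried by simplices of diameter $\leq2$, with $\sum_\sigma\|w(\sigma)\|_q^q<\infty$. Write $x_0$ for the first vertex of a $(d-1)$-simplex $\tau$, and assume that:
\begin{enumerate}
\item for each $R$ and all but finitely many $\tau$ of diameter $\leq R$, the vector $u(\tau)$ is fixed by $A_{B(x_0,R)}$;
\item $a_{x_0}\,\del w(\tau)=-\del w(\tau)$ for all $\tau$;
\item $\sum_\tau\pgen{u(\tau)\mid\del w(\tau)}\neq0$ (this sum is finite by 1 and 2).
\end{enumerate}
Then $\lpH^d(G)$ is infinite dimensional.
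\end{prop}

\begin{proof}
Write the elements of $G$ as $[\alpha,x]=\alpha^{-1}x$ with $\alpha\in A$ and $x\in H$. Right multiplication by $a_1$ replaces $\alpha$ by $a_x\alpha$, while generators of $H$ only move $x$. So if $[\alpha,x]$ and $[\alpha',x']$ are at distance $\leq R$, then $\dist(x,x')\leq R$ and $\alpha'\alpha^{-1}\in A_{B(x,R)}$.

Let $c$ be the coboundary of the function
\[
([\alpha_0,x_0],\dots,[\alpha_{d-1},x_{d-1}])\mapsto u(x_0,\dots,x_{d-1})(\alpha_0).
\]
Then $\delta c=0$ and, since $\delta u=0$,
\[
c([\alpha_0,x_0],\dots,[\alpha_d,x_d])=u(x_1,\dots,x_d)(\alpha_1)-u(x_1,\dots,x_d)(\alpha_0).
\]
By 1, on simplices of diameter $\leq R$ this vanishes unless $(x_1,\dots,x_d)$ belongs to a finite set. Hence $c\in C^d_p(G)$.

Let $K_x=A_{B(x,2)}$ and let $e_x$ be the average over this finite group. For $\sigma=(x_0,\dots,x_k)$ of diameter $\leq2$ and $v\in\ell^qA$, define a chain on $G$ by
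\[
\mathcal{L}(\sigma,v)=\sum_{\alpha\in A}v(\alpha)\;\mathbb{E}\,\big([\kappa_0\alpha,x_0],\dots,[\kappa_k\alpha,x_k]\big),
\]
where the $\kappa_i$ are independent and uniform in $K_{x_i}$. This chain lies over $\sigma$, its norm is at most $\|v\|_q$, and its simplices have uniformly bounded diameter. Moreover $\mathcal L$ commutes with $\del$. As $a_{x_0}$ belongs to every $K_{x_i}$, one has $\mathcal L(\sigma,a_{x_0}v)=\mathcal L(\sigma,v)$. By 2, $z=\sum_\sigma\mathcal L(\sigma,w(\sigma))$ is therefore an $\ell^q$-cycle. Pairing with $z$ is continuous on $C^d_p(G)$ and vanishes on $\delta C^{d-1}_p(G)$.

Put $u'(\tau)=e_{x_0}u(\tau)$. Then $\delta u'(x_0,\dots,x_d)=(e_{x_1}-e_{x_0})u(x_1,\dots,x_d)$, so $\pgen{c\mid z}=\pgen{\delta u'\mid w}=\pgen{\delta(u'-u)\mid w}$. By 1, $u'-u$ is non-zero on only finitely many simplices of diameter $\leq2$. By 2, $e_{x_0}\del w(\tau)=0$. Thus
\[
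\pgen{c\mid z}=\pgen{u'-u\mid\del w}=-\sum_\tau\pgen{u(\tau)\mid\del w(\tau)}\neq0.
\]
Finally, $\pgen{gc\mid z}\to0$ as $g\to\infty$ in $G$. If $g_1,\dots,g_k$ are far apart, the matrix $(\pgen{g_ic\mid g_jz})_{i,j}$ is invertible, so the classes of the $g_ic$ are independent.
\end{proof}

\subsection{A tower of finite groups}\label{sstower}

The index $n$ runs through the integers $\geq n_0$, where $n_0$ is large and will be fixed in \S{}\ref{sslabel}. Let
\[
N_n=\lceil e^{\sqrt n}\,\rceil\qquad\text{and}\qquad Q_n=2^{N_n^2}.
\]
Note that $Q_{n+1}=Q_n^{1+o(1)}$. The constructions come in two versions, distinguished by a {\bfseries sign}: the sign $-$ is used for $p<2$ and the sign $+$ for $p>2$.

Let $W_n=(\zz/2)^2\wr\Sym(N_n)$ be the permutational wreath product. Its order is $Q_n^{o(1)}$. Let $b_n,\mu_n$ generate the copy of $(\zz/2)^2$ at the point $1$, and put
\[
W_n^*=(\zz/2)^2\wr\Sym(\{2,\dots,N_n\}),\qquad M_n=\pgen{b_n}\times\pgen{\mu_n}\times W_n^*.
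\]
Let $m_n$ be the projector of $M_n$ for the character which is $-1$ on $\mu_n$ and trivial on $b_n$ and $W_n^*$. It has $7$ signed generators, since three involutions generate a symmetric group. For $\varsigma\in\Sym(N_n)$,
\[\eqtag\label{eqm}
\varsigma m_n=m_n\varsigma=m_n\ \text{ if }\varsigma(1)=1,\qquad m_n\varsigma m_n=0\ \text{ otherwise.}
\]
Indeed, in the second case $\varsigma^{-1}\mu_n\varsigma\in W_n^*$, while $m_n\mu_n=-m_n$.

Next take the extraspecial group generated by involutions $\iota,\mathsf x_l,\mathsf z_l$ (for $l\in\zz/N_n^2$), which all commute except that $[\mathsf x_l,\mathsf z_l]=\iota$. Let $E_n$ be its semi-direct product with the dihedral group $\mathsf D$ acting on the indices. Let $e_{\mathsf x}$, $e_{\mathsf z}$ and $e_{\mathsf D}$ be the averages over $\pgen{\mathsf x_l}_l$, $\pgen{\mathsf z_l}_l$ and $\mathsf D$. Put $y_n=\tfrac{1-\iota}{2}e_{\mathsf z}e_{\mathsf D}$ and
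\[
y_n'=\tfrac{1-\iota}{2}e_{\mathsf x}e_{\mathsf D},\ \ \vartheta_n=Q_n^{-1}\quad(\text{sign }-),\qquad\quad y_n'=y_n,\ \ \vartheta_n=1\quad(\text{sign }+).
\]
Both $y_n$ and $y'_n$ are projectors with $4$ signed generators. If $\mathsf x\in\pgen{\mathsf x_l}_l$ is not trivial, then $[\mathsf x,\mathsf z_l]=\iota$ for some $l$, so $y_n\mathsf xy_n=0$. This and the symmetric statement give
\[\eqtag\label{eqy}
y_ny_n'y_n=\vartheta_ny_n\qquad\text{and}\qquad y_n'y_ny_n'=\vartheta_ny_n'.
\]
For the sign $-$, $y_ny_n'=\frac{1-\iota}2e_{\mathsf z}e_{\mathsf x}e_{\mathsf D}$ has constant modulus on $E_n$. Hence
\[\eqtag\label{eqnorm}
\|y_ny_n'\|_s=\|y_n'y_n\|_s=
\begin{cases}Q_n^{2/s-2+o(1)}&(\text{sign }-),\\ Q_n^{1/s-1+o(1)}&(\text{sign }+).\end{cases}
\]

Let $W_n^0,W_n^1$ be two more copies of $W_n$, with projectors $m_n^0,m_n^1$. Put
\[
\Lambda_n=W_n^0\times W_n^1\times W_n\times E_n,\qquad\bar m_n=m_n^0m_n^1m_n,\qquad e_n=\bar m_ny_n.
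\]
The projector $e_n$ has $25$ signed generators, and $e_n(1)^{-1}=Q_n^{1+o(1)}$.

Define finite groups $\cA_n$ inductively, starting with $\cA_{n_0}=\Lambda_{n_0}$. The group $\cA_n$ will contain the direct product
\[
C_n=\prod_{k\leq n}\big(W_k^0\times W_k^1\times M_k\big)=D_n\times\pgen{b_n},
\]
where $D_n$ is obtained by omitting the factor $\pgen{b_n}$ of $M_n$. Set
\[
\cA_{n+1}=\Lambda_{n+1}^{\;\cA_n/D_n}\rtimes\cA_n .
\]
For $\lambda\in\Lambda_{n+1}$, let $\lambda^\circ$ be the function on $\cA_n/D_n$ equal to $\lambda$ at the coset $D_n$ and trivial elsewhere. \emph{We identify $\lambda$ with $\lambda^\circ\cdot b_n\lambda^\circ b_n$}, the function equal to $\lambda$ at the two cosets $D_n$ and $b_nD_n$. Then $C_n\Lambda_{n+1}$ is a direct product, so the induction can continue. The element $\lambda^\circ$ commutes with $D_n$, and
\[\eqtag\label{eqconj}
\lambda^\circ b_n\lambda^\circ=\lambda b_n\qquad\text{if }\lambda^2=1.
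\]
Let $\cA=\bigcup_n\cA_n$ and let $\pr_n:\cA\to\cA_n$ be the natural retraction. For $k>n$, the subgroup $\Lambda_k$ commutes with $C_n$ and is killed by $\pr_n$.

The next lemma is where the exponent $2$ gets excluded. Define
\[
T_n(v)=\frac{1}{\vartheta_n\,e_n(1)}\;e_ny_n'\,v\,y_n'y_n .
\]

\begin{lem}\label{tlimit}
For every $s>2$, the limit $\pi_n=\lim_{l\to\infty}T_nT_{n+1}\cdots T_l(1)$ exists in $\ell^s\cA$. It is supported in the group generated by the $\Lambda_k$ with $k\geq n$. It satisfies $\pi_n=T_n(\pi_{n+1})$ and $\pi_n(1)=1$, and $\|\pi_n\|_s\leq Q_n$ for large $n$.
\end{lem}

\begin{proof}
By \eqref{eqy}, $T_{l+1}(1)=e_{l+1}/e_{l+1}(1)$. So $v=T_{l+1}(1)-1$ is supported in $\Lambda_{l+1}\setminus\{1\}$ and $\|v\|_s\leq Q_{l+1}^{1/s+o(1)}$. For $l\geq n-1$, the difference of two consecutive terms of the sequence is $\Delta_l=T_n\cdots T_l(v)$, that is
\[
\Delta_l=\Big(\prod_{k=n}^l\frac1{\vartheta_ke_k(1)}\Big)\,(y_ny_n')\cdots(y_ly_l')\cdot v\cdot\bar m_n\cdots\bar m_l\cdot(y_l'y_l)\cdots(y_n'y_n).
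\]
We claim that all the group elements obtained by expanding this product are distinct and different from $1$. This is clear if $l=n-1$, so let $l\geq n$.

First, the map $(\alpha_n,\dots,\alpha_l,c)\mapsto\alpha_n\cdots\alpha_lc$ is injective on $E_n\times\dots\times E_l\times C_l$. Indeed, $\pr_n$ sends this element to $\alpha_n\pr_n(c)\in E_n\times C_n$, which determines $\alpha_n$; cancel $\alpha_n$ and repeat. Now a term of the expansion has the form $\alpha\lambda c\alpha'=(\alpha\lambda\alpha^{-1})\,\alpha c\alpha'$, with $\alpha=\alpha_n\cdots\alpha_l$, $\alpha'=\alpha_l'\cdots\alpha_n'$ and $\lambda\neq1$. In the wreath product $\cA_{l+1}$, the function $\alpha\lambda\alpha^{-1}$ has value $\lambda$ on $\alpha C_l/D_l$ and is trivial elsewhere. It determines $\lambda$ and $\alpha C_l$, hence all the $\alpha_k$. Then $c\alpha'$ is known, and its inverse determines $c$ and the $\alpha_k'$. This proves the claim.

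Consequently $\Delta_l(1)=0$ and the $\ell^s$-norms of the factors multiply. Put $\eps=1-2/s>0$. For either sign, \eqref{eqnorm} gives
\[
\frac{\|y_ky_k'\|_s^2}{\vartheta_ke_k(1)}\leq Q_k^{-\eps+o(1)}.
\]
Also $\|\bar m_n\cdots\bar m_l\|_s\leq 1$. So, for large $n$, $\|\Delta_l\|_s\leq Q_{l+1}^{1/2}\prod_{k=n}^lQ_k^{-\eps/2}$. As $Q_{l+1}=Q_l^{1+o(1)}$, each of these bounds is at most half the previous one when $n$ is large. The limit then exists and $\|\pi_n-1\|_s\leq2Q_n^{1/2}$. The remaining values of $n$ follow by applying the bounded operators $T_k$.
\end{proof}

\subsection{Currents and potentials}\label{ssseq}

The translates of our circuit will act on the circuit itself through some auxiliary finite groups. In the rest of this section these are arbitrary. For each $n$, let
\[\eqtag\label{eqOmega}
\Omega_n=\Omega_n^0\rtimes(\Omega_n^1\times\Omega_n^2)
\]
be a group of order $\leq N_n$, and let $\chi_n:\Omega_n\to\{\pm1\}$ be a character which is trivial on $\Omega_n^0$.

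The group $\Omega_n$ acts on its cosets modulo $\Omega_n^1\Omega_n^2$, modulo $\Omega_n^0\Omega_n^2$ and modulo $\Omega_n^0\Omega_n^1$. In each case number the cosets, starting with the trivial one. This gives three homomorphisms to $\Sym(N_n)$, which we regard respectively as
\[
\kappa_n^0:\Omega_n\to W_n^0,\qquad\kappa_n^1:\Omega_n\to W_n^1,\qquad\nu_n:\Omega_n\to W_n.
\]
Put $\kappa_n=\kappa_n^0\kappa_n^1$ and $\hA=\cA\times\bigoplus_n\Omega_n$. For $\omega\in\Omega_n$, let $\hat\omega=(\kappa_n(\omega),\omega)\in\hA$.

A function $v$ on $\hA$ is an {\bfseries $n$-current} if $\hat\omega v=v$ for all $\omega\in\Omega_k^0$ and $k\leq n$. It is an {\bfseries $n$-potential} if $\hat\omega v=\chi_k(\omega)v$ for all $\omega\in\Omega_k^1$ and $k\leq n$. Both spaces are preserved by $W_n$, by $\Lambda_{n+1}$ and by the $\lambda^\circ$ with $\lambda\in\Lambda_{n+1}$, as these commute with the elements $\hat\omega$ involved. By \eqref{eqOmega}, they are also preserved by $\hat\omega$ for $\omega\in\Omega_n^2$.

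\begin{lem}\label{tseq}
Fix a sign. There are $n$-currents $f_n$ and $n$-potentials $g_n$, both fixed by $m_k$ for all $k\leq n$, with the following properties.
\begin{enumerate}
\item For every $p$ in the range of the sign, $f_n\in\ell^p\hA$, $g_n\in\ell^q\hA$, and $\|g_n\|_q=O(Q_n^{-K})$ for all $K$.
\item Write $(\xi_n,\eta_n)=(f_n,g_n)$ for the sign $-$ and $(\xi_n,\eta_n)=(g_n,f_n)$ for the sign $+$. There are projectors $e_n'\in\rr\Lambda_n$ with $25$ signed generators such that, for $n>n_0$,
\[
e_n\eta_{n-1}=\eta_{n-1},\quad e_n(\xi_n-\xi_{n-1})=0,\quad e_n'\xi_n=\xi_n,\quad e_n'(\eta_n-\eta_{n-1})=0.
\]
\item $\pgen{f_{n_0}\mid g_{n_0}}=1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i\in\{0,1\}$ let $\sigma_n^i=\sum_{\omega\in\Omega_n^i}\chi_n(\omega)\hat\omega$. A non-trivial element of $\Omega_n^i$ moves the point $1$ under $\kappa_n^i$ and fixes it under $\kappa_n^{1-i}$. By \eqref{eqm}, $m_n^i\sigma_n^im_n^i=m_n^i$ and $\sigma_n^i$ commutes with $m_n^{1-i}$. It also commutes with $W_n$, with $E_n$ and with $\Lambda_k\times\Omega_k$ for $k>n$.

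Let $(i,j)=(0,1)$ for the sign $-$ and $(i,j)=(1,0)$ for the sign $+$. Put $e_n'=m_n^jy_n'$ and $\xi_{n_0-1}=\zeta_{n_0-1}=1$, and define
\[
\xi_n=\vartheta_n^{-1}\sigma_n^iy_n'e_n\,\xi_{n-1},\qquad\zeta_n=e_n(1)^{-1}\sigma_n^jy_n'e_n\,\zeta_{n-1},\qquad\eta_n=\pi_{n+1}\zeta_n.
\]
The last formula is also used for $n=n_0-1$. For $k\leq n$ and $\omega\in\Omega_k$, the elements $m_k$ and $\hat\omega$ commute with $\pi_{n+1}$ and with the factors of index $>k$. The required equivariance is then read off from the factor of index $k$.

We check 2 for all $n\geq n_0$. The first identity follows from $\pi_n=T_n(\pi_{n+1})$, and the third is immediate. The second follows from $\bar m_n\sigma_n^i\bar m_n=\bar m_n$ and \eqref{eqy}. For the fourth, $m_n^j\sigma_n^j\bar m_n=\bar m_n$ and \eqref{eqy} show that
\[
e_n'\eta_n=e_n(1)^{-1}\,\bar m_ny_n'\,\pi_{n+1}\,y_n'y_n\,\zeta_{n-1}=e_n'\,T_n(\pi_{n+1})\,\zeta_{n-1}=e_n'\eta_{n-1}.
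\]
As projectors are self-adjoint, the four identities give
\[
\pgen{\xi_n\mid\eta_n}=\pgen{\xi_n\mid\eta_{n-1}}=\pgen{\xi_{n-1}\mid\eta_{n-1}}.
\]
Since $\pgen{\xi_{n_0-1}\mid\eta_{n_0-1}}=\pi_{n_0}(1)=1$, this proves 3.

For 1, note that $\xi_n$ is finitely supported and that $\eta_n\in\ell^s$ for all $s>2$. If two functions are supported in subgroups with trivial intersection, the norm of their product is the product of their norms. Thanks to the retractions $\pr_k$, this applies successively to all the factors of $g_n$. For the sign $+$, the factor of index $k$ has norm at most $N_k\|e_k\|_q=Q_k^{1/q-1+o(1)}$. For the sign $-$, one has $q>2$; the factor of index $k$ has norm at most $Q_k^{2/q-1+o(1)}$ by \eqref{eqnorm}, and $\|\pi_{n+1}\|_q\leq Q_{n+1}$ for large $n$. In both cases $\|g_n\|_q=O\big(Q_{n+1}\prod_{k\leq n}Q_k^{-\eps}\big)$ for some $\eps>0$. This is $O(Q_n^{-K})$ for all $K$ because $Q_{k+1}=Q_k^{1+o(1)}$.
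\end{proof}

\subsection{Switches and the circuit}\label{sscirc}

A {\bfseries switch} of level $n$ is an element $\beta=\pm\lambda$ with $\lambda\in\Lambda_{n+1}$ and $\lambda^2=1$. Given $\beta$, let $b=b_n$ if $\beta=\lambda$ and $b=\mu_nb_n$ if $\beta=-\lambda$. Let $b'=\mu_nb$. For $i,j\in\{0,1\}$ put
\[
U_{ij}=\lambda^\circ\,b^i\,(b')^j\qquad\text{and}\qquad\nu_{ij}^\beta(\omega)=U_{ij}\,\nu_n(\omega)\,U_{ij}^{-1}.
\]
Each $\nu_{ij}^\beta:\Omega_n\to\cA_{n+1}$ is a homomorphism which is trivial on $\Omega_n^0\Omega_n^1$. Its image commutes with that of $\kappa_n$. The next lemma says that a switch lets currents through where $\beta=-1$, and lets the potential drop where $\beta=1$.

\begin{lem}\label{tswitch}
Let $f\in\ell^p\hA$ be an $n$-current and $g\in\ell^q\hA$ an $n$-potential, both fixed by $m_n$. Assume $\beta f=-f$ and $\beta g=g$. Then $f=f^0+f^1$ and $g=g^0+g^1$, where the $f^i\in\ell^p\hA$ are $n$-currents, the $g^j$ are $n$-potentials with $\|g^j\|_q\leq N_n\|g\|_q$, and
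\[
\nu_{ij}^\beta(\omega)\hat\omega\,f^i=f^i,\qquad\nu_{ij}^\beta(\omega)\hat\omega\,g^j=\chi_n(\omega)g^j
\]
for all $i,j\in\{0,1\}$ and $\omega\in\Omega_n^2$.
\end{lem}

\begin{proof}
Write $\tilde\omega=\nu_n(\omega)\hat\omega$, so that $\nu_{ij}^\beta(\omega)\hat\omega=U_{ij}\tilde\omega U_{ij}^{-1}$. Let $v$ be fixed by $m_n$. Then $\lambda^\circ v$ is fixed by $W_n^*$ and negated by $\mu_n$. By \eqref{eqconj},
\[
b\lambda^\circ v=\lambda^\circ\beta v\qquad\text{and}\qquad b'\lambda^\circ v=-\lambda^\circ\beta v.
\]
If $\omega\in\Omega_n^2$ is not trivial, then $\nu_n(\omega)$ moves the point $1$, so $\tilde\omega^{-1}b\tilde\omega$ and $\tilde\omega^{-1}b'\tilde\omega$ lie in $W_n^*$. Hence $b$ and $b'$ both fix $\tilde\omega\lambda^\circ v$. Now put
\[
\bar f=\tfrac12\sum_{\omega\in\Omega_n^2}\tilde\omega\lambda^\circ f\qquad\text{and}\qquad\bar g=\tfrac12\sum_{\omega\in\Omega_n^2}\chi_n(\omega)\,\tilde\omega\lambda^\circ g.
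\]
In these sums $b$ and $b'$ can only affect the term $\omega=1$. Therefore
\[
b'\bar f=\bar f,\qquad\bar f-b\bar f=\lambda^\circ f,\qquad b\bar g=\bar g,\qquad\bar g-b'\bar g=\lambda^\circ g.
\]
So $f^i=(-1)^iU_{ij}\bar f$ does not depend on $j$, and $g^j=(-1)^jU_{ij}\bar g$ does not depend on $i$. These vectors have the stated properties.
\end{proof}

The circuit is drawn on three rows of the grid $\zz^2$, called bottom, middle and top. Their ordinates are $-3,-2,-1$ for the sign $-$ and $1,2,3$ for the sign $+$. Level $n$ lies between the abscissas $350n$ and $350(n+1)$, and consists of $50$ blocks of width $7$. Inside a block, write $k_b,k_m,k_t$ for the three vertices of relative abscissa $k\in\{0,\dots,7\}$. A block has two routes $\mathcal R_0,\mathcal R_1$, and $\mathcal R_i$ contains two distinguished edges $X_{i0},X_{i1}$ called {\bfseries doors}. There are two kinds of blocks.
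\begin{itemize}
\item In a {\bfseries parallel block}, $\mathcal R_0=(1_t,1_m,2_m,3_m,3_b)$ and $\mathcal R_1=(4_t,4_m,5_m,6_m,6_b)$. The doors are the horizontal edges of the routes.
\item In a {\bfseries series block}, $\mathcal R_0=(1_t,2_t,3_t,4_t,5_t)$ and $\mathcal R_1=(1_t,1_m,2_m,3_m,4_m,5_m,5_t)$. The doors are the first two edges of $\mathcal R_0$ and the last two horizontal edges of $\mathcal R_1$.
\end{itemize}
The midpoints of distinct doors have distinct half-integer abscissas.

The first $25$ blocks of level $n$ correspond to the signed generators of $e_{n+1}$, and the last $25$ to those of $e_{n+1}'$. For the sign $-$, the first $25$ are parallel and the last $25$ are series. For the sign $+$ it is the reverse. The switch of a parallel block is its signed generator, and the switch of a series block is the negative of its signed generator. If $X$ is the door $X_{ij}$ of a block with switch $\beta$, write $\nu_X=\nu_{ij}^\beta$.

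The {\bfseries source} is the edge joining the middle and top rows at abscissa $350n_0$. The {\bfseries open} edges are the vertical edge just below the source, together with all edges other than doors in the routes and in the top and bottom rows of the blocks. All remaining edges of $\zz^2$ are {\bfseries closed}. Neither this drawing nor the switches depend on the groups $\Omega_n$.

\begin{prop}\label{tcirc}
Fix a sign and $p$ in its range. There are a function $V:\zz^2\to\ell^q\hA$ and a function $I$ from the unit squares of the grid to $\ell^p\hA$, both vanishing outside the half-strip occupied by the circuit, such that:
\begin{enumerate}
\item $V$ does not jump along open edges, and $I$ does not jump across closed edges;
\item if $X$ is a door of level $n$ and $\omega\in\Omega_n^2$, then $\nu_X(\omega)\hat\omega$ fixes the jump of $I$ across $X$ and multiplies the jump of $V$ along $X$ by $\chi_n(\omega)$;
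\item at the source, the jumps of $I$ and $V$ are $\pm f_{n_0}$ and $\pm g_{n_0}$;
\item the values of $V$ at abscissas $\geq350n$ are $n$-potentials, and the values of $I$ to the right of the abscissa $350n-1$ are $n$-currents;
\item the values of $V$ on level $n$ have $\ell^q$-norm $O(Q_n^{-1})$.
\end{enumerate}
\end{prop}

\begin{proof}
We define $V$ together with a divergence-free flow on the edges. Say that the state at one end of a block is $(f,g)$ if the following holds there: the top row carries $f$ to the right, the bottom row carries $f$ to the left, and $V$ is $g$ on the top row and $0$ on the other two. The initial state is $(f_{n_0},g_{n_0})$, and the flow is closed up through the source and the edge below it. Let $V=0$ on the bottom row and at all vertices which are neither on the top row nor on a route.

Consider a block of level $n$ with switch $\beta$. Let $f,\tilde f$ be $n$-currents and $g,\tilde g$ be $n$-potentials, all fixed by $m_n$.

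A parallel block passes from the state $(f,g)$ to the state $(f-\tilde f,g)$ whenever $\beta\tilde f=-\tilde f$ and $\beta g=g$. For this, apply Lemma \ref{tswitch} to $(\tilde f,g)$, send $\tilde f^i$ along $\mathcal R_i$, and let $V$ drop by $g^j$ along $X_{ij}$.

A series block passes from $(f,g)$ to $(f,g-\tilde g)$ whenever $\beta f=-f$ and $\beta\tilde g=\tilde g$. For this, apply Lemma \ref{tswitch} to $(f,\tilde g)$, send $f^i$ along $\mathcal R_i$, and let $V$ drop by $\tilde g^j$ along $X_{ij}$.

Let $e$ be $e_{n+1}$ or $e'_{n+1}$, with signed generators $\beta_i$. By \eqref{eqgen}, a vector $v$ with $ev=0$ is the sum of the $25$ vectors $(1-\beta_i)c_iv$, and the $i$-th one is negated by $\beta_i$. Multiplication by $\rr\Lambda_{n+1}$ preserves $n$-currents, $n$-potentials and vectors fixed by $m_n$. Hence $25$ parallel blocks pass from $(f,g)$ to $(f',g)$ if $eg=g$ and $e(f-f')=0$. Likewise $25$ series blocks pass from $(f,g)$ to $(f,g')$ if $ef=f$ and $e(g-g')=0$. By Lemma \ref{tseq}.2, level $n$ passes from $(f_n,g_n)$ to $(f_{n+1},g_{n+1})$.

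Let the value of $I$ on a square be the total rightward flow on the horizontal edges above it. Since the flow is divergence-free, the jump of $I$ across any edge is the flow on that edge, up to sign. Properties 1--4 hold by construction. On level $n$, the values of $V$ have norm at most $Q_{n}^{O(1)}(\|g_n\|_q+\|g_{n+1}\|_q)$, so 5 follows from Lemma \ref{tseq}.1.
\end{proof}

\section{The group and its reduced $\ell^p$-cohomology}\label{sgroup}

\subsection{A rigid ray}\label{ssray}

Let $L=\zz/3\wr\zz$. Its elements are pairs $(v,k)$, where $v:\zz\to\zz/3$ is finitely supported and $k\in\zz$ is the height. Use the three generators $(v,1)$ with $v$ supported in $\{0\}$. If $(v,k)$ and $(v',k')$ are at distance $\leq R$, then $|k-k'|\leq R$ and $v=v'$ outside $[k-R,k+R[$.

Let $\mathsf c:\nn\to\{0,1,2\}$ be the word $2\,1\,2\,10\,2\,11\,2\,100\,2\cdots$, which lists the positive integers in binary, separated by the letter $2$. A subword containing two separators occurs only once in $\mathsf c$. Any $2\log_2t+4$ consecutive positions in $[0,t[$ contain two separators. Let $\gamma(t)=(\mathsf c\cdot\mathbf 1_{[0,t[}\,,t)$; this is a geodesic ray of $L$.

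From now on $H=L^d$, with the word metric given by the maximum over the $d$ coordinates. For $x\in H$, let $t(x)$ be the height of the first coordinate and $t(x)+s_i(x)$ the height of the $i$-th one, for $2\leq i\leq d$. If $t(x)\geq0$, let $r(x)$ be the distance from $x$ to $(\gamma(t(x)),\dots,\gamma(t(x)))$. The functions $s_i$ and $r$ are $2$-Lipschitz and $|s_i|\leq r$. The {\bfseries flat} is $P=\gamma(\nn)^d$. On it, $r=\max_i|s_i|$.

Let $t_0=(350n_0-1)^{4/3}$. A site has {\bfseries level} $n$ if $350n\leq t^{3/4}<350(n+1)$; level $n_0$ is extended down to $t=t_0$. All the labellings to be constructed are supported in the tube
\[
\cU=\{x\in H\mid t(x)\geq t_0\text{ and }r(x)\leq\ln t(x)\}.
\]
A set $F\subset H$ is {\bfseries short} if $t^{3/4}$ varies by at most $\tfrac14$ on $F\cap\cU$. Note that
\[\eqtag\label{eqlong}
t_2^{3/4}-t_1^{3/4}>\tfrac14\quad\Longrightarrow\quad t_2-t_1>\tfrac14t_2^{1/4}.
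\]

\begin{lem}\label{trigid}
Assume $n_0$ is large. Let $h\in H\setminus\{1\}$, and let $x_1,x_2$ be sites all of whose coordinates are within distance $R\geq 0$ of $\gamma(\nn)$. If $hx_1,hx_2\in\cU$ and $t(hx_2)^{3/4}-t(hx_1)^{3/4}>\tfrac14$, then $t(hx_2)\leq(10R)^4$. In particular, $hP$ is short.
\end{lem}

\begin{proof}
Put $t_l=t(hx_l)$ and $R'=R+\ln t_2$, and suppose $t_2>(10R)^4$. By \eqref{eqlong}, the interval $\mathcal J=[t_1+R',t_2-R'[$ has length at least $\frac1{20}t_2^{1/4}-2\ln t_2$. For large $n_0$ it therefore contains two separators.

Let $(v,k)$ be any coordinate of $h$. For $l=1,2$ there is $t_l'\in\nn$ such that $(v,k)\gamma(t_l')$ is within $R'$ of $\gamma(t_l)$. Compare the lamps at a position $j\in\mathcal J$. For $l=1$ this gives $v(j)=0$. For $l=2$ it then gives $\mathsf c(j-k)=\mathsf c(j)$. Hence $k=0$. Now $v$ vanishes outside each of the two disjoint intervals $[t_l-R',t_l+R'[$, so $v=0$. Thus $h=1$, a contradiction.
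\end{proof}

\subsection{Walls and labellings}\label{sslabel}

Let $\rho:[t_0,\infty[\,\to[10^4,\infty[$ be non-decreasing, $1$-Lipschitz, unbounded, and equal to $10^4$ on level $n_0$. It will be chosen to grow very slowly. Let $\rho_n$ be its supremum on level $n$. Put
\[
S=\{x\in H\mid t\geq t_0,\ r\leq20\rho(t)\},\qquad\Psi(x)=\Big(t^{3/4},\frac{s_2}{\rho(t)},\dots,\frac{s_d}{\rho(t)}\Big),
\]
and let $S_n$ be the part of $S$ of level $n$. Give $\rr^d$ the supremum norm and view the two circuits in $\zz^2\times\{0\}\subset\rr^d$. The map $\Psi$ will serve to pull them back to $H$.

Fix a sign. A {\bfseries wall site} is a site $x\in P\cap S$ such that
\begin{itemize}
\item $r(x)\leq5\rho(t(x))$,
\item some coordinate of $\Psi(x)$ is within $\frac1{100}$ of $\frac12+\zz$, and
\item $\Psi(x)$ is at distance $>\frac1{10}$ from the midpoint of every open edge.
\end{itemize}
A wall site is a {\bfseries door site} (of the door $X$) if $\Psi(x)$ is within $\frac1{10}$ of the midpoint of $X$.

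We now define, by induction on $n$, finitely supported labellings $\psi_n$ which do not depend on the sign. Let $\Theta_n$ be the support of $\psi_n$ and $\Omega_n$ the group generated by its values. The following will hold.
\begin{itemize}
\item[(a)] $S_n\subset\Theta_n\subset\cU$, and on $\Theta_n$ the function $t^{3/4}$ stays within $\frac1{100}$ of the interval defining level $n$.
\item[(b)] For each $x\in\Theta_n$, the Dirac labelling $\epsilon_x$ is a component of $\psi_n$.
\item[(c)] $|\Omega_n|\leq N_n$.
\item[(d)] The values of $\psi_n$ on $P$ commute.
\end{itemize}

For each sign these properties give the data of \S{}\ref{ssseq}. Let $\Omega_n^2$ be generated by the values of $\psi_n$ at door sites, and $\Omega_n^1$ by its values at the other wall sites. By (b) and (d), the Dirac components at wall sites define a retraction of $\Omega_n$ onto the elementary abelian group $\Omega_n^1\times\Omega_n^2$. Let $\Omega_n^0$ be its kernel. It contains $\psi_n(x)$ whenever $x$ is not a wall site. Let $\chi_n(\psi_n(x))$ be $-1$ if $x$ is a wall site of level $n$, and $1$ otherwise. By (b) this defines a character.

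With these data, define $\phi^\pm:H\to\cA$ by
\[
\phi^\pm(x)=
\begin{cases}
\nu_X(\psi_n(x))\,\kappa_n(\psi_n(x))&\text{if $x$ is a site of a door $X$ of level $n$,}\\[.5ex]
\prod_n\kappa_n(\psi_n(x))&\text{otherwise.}
\end{cases}
\]
The factors commute, so this is a labelling. By (a), a door site of level $n$ lies in no $\Theta_k$ with $k\neq n$. Put $\phi=(\phi^-,\phi^+)$ and $\phi_j=(\pr_j\circ\phi^-,\pr_j\circ\phi^+)$. The retraction $\pr_j$ kills all the factors of index $n>j$. Hence $\phi_j$ is defined as soon as $\psi_{n_0},\dots,\psi_j$ are. It is supported in the part of $\cU$ of level $\leq j+1$, and it agrees with $\phi$ on the levels $<j$.

Here is the definition of $\psi_n$. Let $\cU_n=\{x\in\cU\mid t(x)\leq(200\rho_n)^4\}$. If this finite set is not empty, let $j(n)$ be one more than the highest level it meets. We shall ensure that
\begin{itemize}
\item[(e)] $j(n)\leq n-3$ whenever $\cU_n\neq\varnothing$.
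\end{itemize}
The components of $\psi_n$ are:
\begin{itemize}
\item the translates $\phi_{j(n)}^h$, for all $h$ such that $hS_n$ meets $\cU_n$;
\item the Dirac labellings at all the sites of $S_n$ and of the supports of these translates.
\end{itemize}

\begin{lem}\label{tshort}
Assume (a)--(e) hold for all $n\leq j$. If $hF$ is short, then $\phi_j^h$ is dominated on $F$ by the Dirac labellings together with the translates of the $\phi_k$, $k<j$.
\end{lem}

\begin{proof}
Fix a sign. A short set contains sites of at most one door. If $hF$ contains no door site, then $\pr_j\circ\phi^\pm=\prod_{n\leq j}\kappa_n\circ\psi_n$ on $hF$, and the images of the $\kappa_n$ commute.

If $hF$ contains a site of a door $X$ of level $n$, then by (a) it meets no $\Theta_k$ with $k\neq n$ and $k\leq j$. If $n>j$, then $\pr_j\circ\phi^\pm$ is trivial on $hF$. If $n\leq j$, recall that $\nu_X$ is trivial on $\Omega_n^0\Omega_n^1$. So, on $hF$, the labelling $\pr_j\circ\phi^\pm$ is the composition of $\psi_n$ with the homomorphism $\omega\mapsto\pr_j(\nu_X(\omega)\kappa_n(\omega))$.

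In all cases $(\psi_n^h)_{n\leq j}$ dominates $\phi_j^h$ on $F$. By (e), its components are of the required form.
\end{proof}

\begin{lem}
One can choose $n_0$ and $\rho$ so that (a)--(e) hold for all $n\geq n_0$.
\end{lem}

\begin{proof}
Property (b) holds by definition. Level $n$ contains $O(n^{1/3})$ values of $t$. Take $n_0$ so large that $t_0>(200\cdot10^4)^4$. As long as $\rho_n=10^4$, the set $\cU_n$ is empty, $\Theta_n=S_n$ and $|\Omega_n|=2^{|S_n|}=e^{O(n^{1/3})}$. If $n_0$ is large enough, (a), (c) and (e) then hold for all such $n$. Fix $n_0$ accordingly, and large enough for Lemma \ref{trigid}.

Now suppose only that $\rho_n\leq\bar\rho$ for some integer $\bar\rho>10^4$. Then $j(n)$, the order of $\cA_{j(n)}$, and the size and diameter of the part of $\cU$ of level $\leq j(n)+1$ are bounded in terms of $\bar\rho$ alone. Also $|S_n|=O(n^{1/3})$, with a constant depending on $\bar\rho$. So $\Theta_n$ is within bounded distance of $S_n$, and $\psi_n$ has $O(n^{1/3})$ components with values in groups of bounded order. Thus (a), (c) and (e) hold once $n$ exceeds a threshold $n(\bar\rho)$ which does not otherwise depend on $\rho$. It suffices to let $\rho$ grow so slowly that, for each $\bar\rho$, one has $\rho_n\leq\bar\rho-1$ for $n\leq n(\bar\rho)$.

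For (d), let $F=P\cap\Theta_n$. We show by induction on $j\leq j(n)$ that each $\phi_j^h$ has commuting values on $F$. If $h=1$, this labelling is trivial on $F$ by (a) and (e). If $h\neq1$, then $hF$ is short by Lemma \ref{trigid}, and Lemma \ref{tshort} reduces the claim to smaller $j$.
\end{proof}

\subsection{Controlling the translates}\label{sstransl}

Let $G=A\rtimes H$ be the group of the labelling $(\phi,\epsilon_1)$.

\begin{lem}\label{tlocfin}
The group $A$ is locally finite. Consequently $G$ is an extension of a locally finite group by $\zz^d$.
\end{lem}

\begin{proof}
Let $F\subset H$ be finite, of diameter $R$. If $hF$ is not short, then $t\leq(4R)^4$ on $hF\cap\cU$ by \eqref{eqlong}. So there is an index $l$, depending only on $R$, such that $\phi=\phi_l$ on every such $hF$. Let $\mathcal F$ be the family of those translates of $\phi_l$ and of $\epsilon_1$ which are non-trivial on $F$. This is a finite family with values in finite groups.

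By induction on $j$, the family $\mathcal F$ dominates every $\phi_j^h$ on $F$: use Lemma \ref{tshort} if $hF$ is short, and the choice of $l$ if it is not. Since the retractions $\pr_j$ separate the points of $\cA$, the family $\mathcal F$ dominates $x\mapsto a_x$ on $F$. Hence $A_F$ is finite.

The last claim follows, since the kernel of the height map $H\to\zz^d$ is locally finite and local finiteness is closed under extensions.
\end{proof}

The next lemma shows that, along each circuit, the $\psi_n$ account for all the translates. Let $S^\pm=\{x\in S\mid\pm s_2(x)>0\}$, and let $\hat\phi^\pm=(\phi^\pm,(\psi_n)_n):H\to\hA$.

\begin{lem}\label{tembed}
For each sign, $a_x\mapsto\hat\phi^\pm(x)$ extends to an injective homomorphism $A_{S^\pm}\to\hA$.
\end{lem}

\begin{proof}
Each component of $\hat\phi^\pm$ is a homomorphic image of a component of $x\mapsto a_x$, so the homomorphism exists. For injectivity, let $F\subset S^\pm$ be finite. By (a) and (b), $\hat\phi^\pm$ dominates all Dirac labellings on $F$. It remains to show, by induction on $j$, that it dominates every $\phi_j^h$ on $F$.

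The set $S^\pm$ contains no door site of the opposite sign. So $(\psi_n)_n$ dominates $\phi^\mp$ on $F$, which settles the case $h=1$. If $hF$ is short, use Lemma \ref{tshort}.

Otherwise, among the sites $x\in F$ with $hx\in\cU$, let $x_1$ have the smallest and $x_2$ the largest value of $t$. Let $n$ be the level of $x_2$. Lemma \ref{trigid} applies with $R=20\rho_n$ and gives $hF\cap\cU\subset\cU_n$. In particular $hS_n$ meets $\cU_n$, so $\phi_{j(n)}^h$ is a component of $\psi_n$. By the choice of $j(n)$, this component agrees with $\phi^h$ on $F$.
\end{proof}

\subsection{Non-vanishing}\label{ssproof}

\begin{teo}\label{tmain}
The group $G$ is finitely generated and is an extension of a locally finite group by $\zz^d$. For every $p\in\,]1,\infty[\,\setminus\{2\}$, the space $\lpH^d(G)$ is infinite dimensional.
\end{teo}

\begin{proof}
By Lemma \ref{tlocfin}, it remains to produce $u$ and $w$ as in Proposition \ref{tcrit}. Take the sign corresponding to $p$ and regard $A_{S^\pm}$ as a subgroup of $\hA$ by Lemma \ref{tembed}. We first work with values in $\ell^p\hA$ and $\ell^q\hA$.

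\medskip
\emph{The cocycle and the chain.} Let $I$ and $V$ be given by Proposition \ref{tcirc}, and extend $V$ by $0$ to $\zz^d$. If $t(x)\geq t_0$ and $r(x)\leq10\rho(t(x))$, let $\mathsf I(x)$ be the value of $I$ on the half-open unit square containing $(\Psi_1(x),\Psi_2(x))$. Otherwise let $\mathsf I(x)=0$. Let $\theta_i$ be the indicator function of $\{s_i\geq0\}$, and put
\[
u(x_0,\dots,x_{d-1})=\big(\mathsf I(x_1)-\mathsf I(x_0)\big)\prod_{i=3}^d\big(\theta_i(x_{i-1})-\theta_i(x_{i-2})\big).
\]
This is a cup product of coboundaries, hence a cocycle.

For $x\in P$ with $t(x)\geq t_0$, let $\mathsf V(x)$ be the value of $V$ at the point of $\zz^d$ nearest to $\Psi(x)$, with halves rounded up. Let $\mathsf V=0$ elsewhere. Use the coordinates $(t,s_2,\dots,s_d)$ to identify $P$ with a subset of $\zz^d$, whose basis is written $\mathbf e_1,\dots,\mathbf e_d$. Put $w=\sum_x\mathsf V(x)\,\square_x$, where
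\[
\square_x=\sum_{\varsigma\in\Sym(d)}\mathrm{sgn}(\varsigma)\,\big(x,\;x+\mathbf e_{\varsigma(1)},\;x+\mathbf e_{\varsigma(1)}+\mathbf e_{\varsigma(2)},\;\dots\big)
\]
is the triangulated unit cube at $x$. Its simplices have diameter $\leq2$ in $H$. The number of cubes used on level $n$ is at most polynomial in $n$. So $\sum_\sigma\|w(\sigma)\|_q^q<\infty$ by Proposition \ref{tcirc}.5.

\medskip
\emph{The action of the generators.} Call a subset of $S$ \emph{small} if $\Psi$ and $r/\rho(t)$ vary by less than $\frac1{100}$ on it. Between two sites of $S$ at distance $R$, the functions $s_i/\rho(t)$ and $r/\rho(t)$ vary by at most $22R/\rho(t)$, and $t^{3/4}$ varies by at most $Rt^{-1/4}$, where $t$ is the smaller height. So subsets of $S$ of diameter $\leq2$ are small. So are all but finitely many subsets of $S$ of any given diameter.

Let $x\in S^\pm$ and let $\{x,x'\}$ be small. If $x\in\Theta_n$, then $\mathsf I(x')$ is an $n$-current and $\mathsf V(x')$ is an $n$-potential, by (a) and Proposition \ref{tcirc}.4. If $x$ is not a door site, then $a_x=\prod_n\widehat{\psi_n(x)}$. If it is a site of a door $X$ of level $n$, then $a_x=\nu_X(\omega)\hat\omega$ with $\omega=\psi_n(x)\in\Omega_n^2$. Together with Proposition \ref{tcirc}.2 and the definition of $\chi_n$, this gives:
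\begin{itemize}
\item[(i)] if $x$ is not a wall site, then $a_x$ fixes $\mathsf I(x')$;
\item[(ii)] if $x$ is a wall site but not a door site, then $a_x$ negates $\mathsf V(x')$;
\item[(iii)] if $x$ is a site of a door $X$, then $a_x$ fixes the jump of $I$ across $X$ and negates the jump of $V$ along $X$.
\end{itemize}

\medskip
\emph{Condition 2.} The chain $\del w$ is carried by the faces of the cubes. The simplices of the face shared by $\square_{x-\mathbf e_i}$ and $\square_x$ have first vertex $x$ and coefficient $\pm(\mathsf V(x)-\mathsf V(x-\mathbf e_i))$. Suppose this coefficient is not $0$. Then $x\in S^\pm$ and $r(x)\leq5\rho(t(x))$. Also $\Psi(x)$ and $\Psi(x-\mathbf e_i)$ are rounded to different points, so some coordinate of $\Psi(x)$ is within $\frac1{100}$ of $\frac12+\zz$.

If $\Psi(x)$ is within $\frac1{10}$ of the midpoint of an edge, then the coefficient is the jump of $V$ along that edge, up to sign. That edge is therefore not open. Hence $x$ is a wall site, and $a_x$ negates the coefficient by (ii) or (iii).

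\medskip
\emph{Condition 1.} We claim the following. Let $u(\tau)\neq0$, and assume that a site $x$ forms a small set with the vertices of $\tau$. Then $x\in S^\pm$, and $a_x$ fixes $u(\tau)$ unless $\Psi(x)$ is within $\frac1{100}$ of the midpoint of the source.

Indeed, $\mathsf I$ is non-zero at some vertex of $\tau$, so $x\in S^\pm$. If $x$ is not a wall site, apply (i). If it is, then $r\leq10\rho(t)$ on $\tau$, so $x_0$ and $x_1$ lie over different squares. One of $\Psi_1(x),\Psi_2(x)$ is then within $\frac1{100}$ of an integer. For $i\geq3$, the function $\theta_i$ is not constant on $\tau$, so $|\Psi_i(x)|\leq\frac1{100}$. As $x$ is a wall site, the other one of $\Psi_1(x),\Psi_2(x)$ is within $\frac1{100}$ of $\frac12+\zz$. Thus $\Psi(x)$ is within $\frac1{100}$ of the midpoint of an edge of $\zz^2$, and $u(\tau)$ is the jump of $I$ across that edge, up to sign. The edge is not closed because $u(\tau)\neq0$. It is not open because $x$ is a wall site. If it is a door, apply (iii). This proves the claim.

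Now fix $R$. Every $\tau$ with $u(\tau)\neq0$ has a vertex where $t\geq t_0$ and $r\leq10\rho(t)$. For all but finitely many such $\tau$ of diameter $\leq R$, the ball $B(x_0,R)$ is therefore a small subset of $S$ which is far from the source. The claim gives condition 1.

\medskip
\emph{Condition 3.} By the claim and condition 2, $\pgen{u(\tau)\mid\del w(\tau)}=0$ unless $\Psi(x_0)$ is within $\frac1{100}$ of the midpoint of the source. Near that point $\rho$ is constant. So there are integers $t^*,s^*$ such that, on the corresponding part of $P$,
\[
\mathsf I=\pm f_{n_0}\mathbf 1_{\{t\geq t^*\}}\qquad\text{and}\qquad\mathsf V=g_{n_0}\mathbf 1_{\{s_2\geq s^*\}}.
\]
There $\del w$ is $\pm g_{n_0}$ times the triangulated hyperplane $\{s_2=s^*\}$. Exactly one simplex of this hyperplane has $u\neq0$: it starts at $(t^*-1,s^*,-1,\dots,-1)$ and increases $t,s_3,\dots,s_d$ in this order. By Lemma \ref{tseq}.3,
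\[
\sum_\tau\pgen{u(\tau)\mid\del w(\tau)}=\pm\pgen{f_{n_0}\mid g_{n_0}}=\pm1.
\]

\medskip
\emph{From $\hA$ to $A$.} The last pairing is the sum of the contributions of the cosets $A_{S^\pm}\alpha\subset\hA$. Choose a coset whose contribution is not $0$. Restrict all the values of $u$ and $w$ to it, identify it with $A_{S^\pm}$, and extend by $0$ to $A$. This operation is linear, does not increase norms and commutes with $a_x$ for $x\in S^\pm$. Only such generators were needed above, so the resulting $u$ and $w$ satisfy the hypotheses of Proposition \ref{tcrit}.
\end{proof}

\begin{rmk}
The cocycle and the cycle depend on $p$ only through the sign. For $p<2$, all the currents are finitely supported. For each $R$, the cocycle is then non-zero on only finitely many simplices of diameter $\leq R$, so its class comes from $H^d(G,\rr G)$. For $p>2$, it is the cycle which belongs to $\ell^s$ for every $s>1$. In both cases the other member of the pair belongs to $\ell^s$ for every $s>2$.
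\end{rmk}

\end{document}
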